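\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\sph}{\widehat{\mathbb C}}
\newcommand{\disk}{\overline{\mathbb D}}
\newcommand{\MM}{\mathcal M}
\newcommand{\VV}{\mathcal V}
\newcommand{\YY}{\mathcal Y}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\BB}{\mathcal B}
\newcommand{\XX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\ovl}{\overline}
\newcommand{\intr}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\md}{\operatorname{mod}}

\begin{document}

\title{Archipelagos of Mandelbrot sets}
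\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the topology of a one-dimensional bifurcation locus near a Misiurewicz parameter with one active critical point, when the Julia set is a Sierpi\'nski carpet or the whole sphere. Each case produces only one space. Any two such loci, whatever the family and the degree, are homeomorphic on full neighborhoods, by a map that is conformal on the stable set. In particular, a single space models an open dense subset of the bifurcation locus in the Airplane part of the slice $\VV_3$, and in the analogous parts of every $\VV_n$. The results do not depend on local connectivity of the Mandelbrot set.
\end{abstract}

\section{Introduction}

McMullen showed that small Mandelbrot sets are dense in bifurcation loci \cite{Mc}. This leaves open how the copies fit together, and what lies between them. In this paper we show that, for a large class of families, the whole arrangement is locally the same.

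\subsection{Beyond Wittner's conjecture}
Let $\VV_n$ be the curve of quadratic rational maps with a marked critical point of period $n$. Let $\MM_n\subset\VV_n$ consist of the maps whose free critical point is not attracted by the marked cycle. The bifurcation locus of $\VV_n$ is $\partial\MM_n$, and $\MM_1=\MM$ is the Mandelbrot set.

Following work of Timorin \cite{T} and of Aspenberg and Yampolsky \cite{AY}, Dudko \cite{D1} proved a refined form of Wittner's conjecture: $\VV_2$ is the mating of $\MM$ with the lamination of the Basilica. His description treats the small copies of $\MM$ as given, so it needs no information on local connectivity of $\MM$ (see \cite{D3} for that problem). It extends to the Rabbit parts of the other slices.

The method uses rays that run through chains of touching Fatou components. In the Airplane part of $\VV_3$ these chains are missing, and Julia sets are often carpets \cite{DFGJ}. Rees studied the combinatorics of this part \cite{Re1} and constructed locally persistent Markov partitions \cite{Re2}. We know of no earlier topological model for an open piece of its bifurcation locus.

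\subsection{Main results}
A continuum in the sphere is \emph{full} if its complement is connected. A family of sets is \emph{null} if, for every $\varepsilon>0$, only finitely many of them have diameter greater than $\varepsilon$.

\begin{definition}
Let $T_1,\dots,T_k\subset\C$ be non-degenerate full continua. An \emph{archipelago of type $(T_1,\dots,T_k)$} is a closed Jordan disc $D$ together with a null family of pairwise disjoint compact subsets of $\intr D$, called \emph{members}, such that:
\begin{itemize}
\item every member $A$ has a type $T_i$ and a \emph{marking} $A\to T_i$, which is a homeomorphism that extends to an orientation preserving homeomorphism between neighborhoods;
\item every open subset of $\intr D$ that does not lie in a single member contains members of all types.
\end{itemize}
\end{definition}

\begin{theorem}[Uniqueness]\label{th:unique}
Let $D$ and $D'$ be archipelagos of the same type. Every orientation preserving homeomorphism $\partial D\to\partial D'$ extends to a homeomorphism $D\to D'$ that induces a bijection between the members and respects types and markings. The images of finitely many members, and of finitely many interior points outside the members, may be prescribed.
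\end{theorem}

Consider a holomorphic family $f_a$ of rational maps of degree at least two over a Riemann surface. We assume that the critical points, counted with multiplicity, are holomorphic functions of $a$. A critical point $c$ is \emph{passive} at $a_0$ if the functions $a\mapsto f_a^n(c(a))$ form a normal family near $a_0$, and \emph{active} otherwise. The \emph{stable set} is the set where all critical points are passive. Its complement is the \emph{bifurcation locus}.

We call $a_0$ a \emph{simple Misiurewicz parameter} if:
\begin{itemize}
\item $f_{a_0}$ is subhyperbolic, that is, each critical orbit is finite or converges to an attracting cycle;
\item exactly one critical point $c$ is active at $a_0$, and it is simple;
\item under $f_{a_0}$, the point $c$ lands on no other critical point, and no other critical point lands on $c$.
\end{itemize}
When we say that a closed parameter disc \emph{is an archipelago}, we require two further properties. Its stable parameters are exactly the interior points of the members. Its members of type $\MM$ are connectedness loci of quadratic-like families, marked by straightening.

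\begin{theorem}[Universality]\label{th:main}
Let $a_0$ be a simple Misiurewicz parameter.
\begin{enumerate}
\item If the Julia set of $f_{a_0}$ is the sphere, then $a_0$ has arbitrarily small neighborhoods that are archipelagos of type $(\MM)$.
\item If it is a Sierpi\'nski carpet, then $a_0$ has arbitrarily small neighborhoods that are archipelagos of type $(\MM,\disk)$.
\end{enumerate}
If $a_0$ and $a_0'$ are two such parameters of the same kind, in any two families, then there is a homeomorphism between neighborhoods that takes $a_0$ to $a_0'$, matches the bifurcation loci, and is conformal on the stable set. On the small copies of $\MM$ it respects straightening.
\end{theorem}

\begin{cor}\label{cor:sphere}
Suppose that throughout the family all critical points but one are preperiodic and not periodic. Then an open dense subset of the bifurcation locus is covered by the interiors of archipelagos of type $(\MM)$.
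\end{cor}

\subsection{Parameter slices $\VV_n$}
Let $\BB_n\subset\VV_n$ be the closure of the set of maps whose free critical point lies in the immediate basin of the marked cycle. Let $p$ be the center of a primitive hyperbolic component of $\MM$ of period $n\ge3$; such centers exist for every $n\geq 3$. Denote by $\VV(p)$ the component of $\VV_n\setminus\BB_n$ that contains $p$. For $n=3$ this is the Airplane part.

\begin{theorem}[Primitive parts of $\VV_n$]\label{th:Vn}
The set $\partial\MM_n\cap\VV(p)$ is non-empty. An open dense subset of it is covered by the interiors of archipelagos of type $(\MM,\disk)$. The members of type $\disk$ are closures of capture components.
\end{theorem}

Thus the generic local topology depends neither on $p$ nor on $n$. Theorem \ref{th:Vngen} gives a version for all centers that lie in a primitive copy of $\MM$.

\begin{cor}\label{cor:Vn}
Let $\DD$ be one of the archipelagos in Theorem \ref{th:Vn}.
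\begin{enumerate}
\item The set $\MM_n\cap\DD$ is locally connected. Collapsing each member of type $\MM$ to a point turns it into a Sierpi\'nski carpet.
\item Hyperbolic maps are dense in $\DD$ if and only if they are dense among quadratic polynomials.
\item Any two members of the same type are exchanged by a homeomorphism of $\VV_n$ that preserves $\MM_n$, is conformal off $\partial\MM_n$, and is the identity outside $\DD$. In particular, $\partial\MM_n$ is not conformally removable for any $n\ge3$.
\end{enumerate}
\end{cor}

Our description is local. It accounts for every parameter in the discs above, including the infinitely renormalizable ones. It does not cover the closed nowhere dense remainder of the bifurcation locus, and we do not prove that all of $\MM_n$ is locally connected.

\subsection{Outline of the paper and conventions}
\textbf{In Section \ref{sec:back}} we state the known results that we use. We also introduce \emph{islands}, which generalize the closed Fatou components of a carpet.

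\textbf{In Section \ref{sec:unique}} we prove Theorem \ref{th:unique}. The argument is modelled on Whyburn's characterization of the carpet \cite{Wh}. Ntalampekos used flexibility of this kind to prove that carpets are not removable \cite{N}.

\textbf{In Section \ref{sec:puzzle}} we construct a puzzle that cuts no island, and transfer it to the parameter plane. The first step adapts Rivera-Letelier's construction of nice sets \cite{Ri}.

\textbf{In Section \ref{sec:shrink}} we show that the small copies of $\MM$ and the parameter islands form a null family. We use the tableau theorem, Shishikura's transfer of moduli \cite{Ro}, and a variant of the decoration theorem \cite{D2,PR}.

\textbf{In Sections \ref{sec:main} and \ref{sec:Vn}} we prove Theorems \ref{th:main} and \ref{th:Vn}.

Calligraphic letters denote parameter sets, and Roman letters denote sets in a dynamical plane. We write $v(a)=f_a(c(a))$ for the active critical value.

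\section{Background}\label{sec:back}

\subsection{Holomorphic motions}
A compact forward invariant set on which some iterate is uniformly expanding is \emph{hyperbolic}. Under small perturbations it moves holomorphically and equivariantly. Suppose that the Julia set contains no recurrent critical point. Then, by Ma\~n\'e's theorem \cite{Ma}, every compact forward invariant subset of it without critical or parabolic points is hyperbolic.

A holomorphic motion over a disc extends to a motion $h_a$ of the sphere \cite{S}. The maps $h_a$ are quasiconformal, uniformly for $a$ in a compact set.

\begin{lemma}[\cite{BuH}, {\cite[\S2]{L1}}]\label{lem:qr}
Let $h_a$ be a holomorphic motion of $\sph$ over a disc, and let $w(a)$ be holomorphic. Then $a\mapsto h_a^{-1}(w(a))$ is quasiregular on every relatively compact subdomain, with a bound on the dilatation that does not depend on $w$. In particular, this map is either constant, or open and discrete.
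\end{lemma}

\subsection{Quadratic-like families}
\begin{theorem}[{\cite[Chapter IV]{DH}, \cite[\S5]{L2}}]\label{th:DH}
Let $G_a\colon U(a)\to Y(a)$ be a holomorphic family of quadratic-like maps over a Jordan domain $\YY$. Suppose that $\partial Y(a)$ moves holomorphically over a neighborhood of $\ovl\YY$, and that $U(a)$ stays a definite distance from $\partial Y(a)$. Suppose also that for $a\in\partial\YY$ the critical value lies on $\partial Y(a)$ and winds once around it. Then straightening is a homeomorphism from the connectedness locus onto $\MM$. It is conformal on the interior and extends to an orientation preserving homeomorphism between neighborhoods.
\end{theorem}

\subsection{Moore's theorem}
We need Moore's theorem with control.

\begin{theorem}\label{th:Moore}
Consider a null family of pairwise disjoint non-degenerate full continua of diameter less than $\varepsilon$ in an open set $S\subset\sph$. There is a continuous surjection $g\colon\sph\to\sph$ whose non-degenerate fibers are exactly these continua. It moves points by less than $2\varepsilon$, satisfies $g(S)=S$, and is a uniform limit of homeomorphisms equal to the identity outside $S$.
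\end{theorem}

Indeed, the decomposition is strongly shrinkable \cite[\S\S5, 13, 25]{Da}. So the quotient map $\pi$ is a uniform limit of homeomorphisms $H_k$ that agree with $\pi$ outside $S$. Take $g=H_k^{-1}\circ\pi$ with $k$ large.

Pulling back a generic small circle by $g$ gives the following.

\begin{cor}\label{cor:curve}
A point outside a null family of pairwise disjoint non-degenerate full continua has arbitrarily small Jordan neighborhoods whose boundaries avoid the family.
\end{cor}

We also use Sierpi\'nski's theorem: a continuum covered by countably many disjoint closed sets lies in one of them.

\subsection{Islands}\label{sub:islands}
Let $f$ be subhyperbolic, with Julia set $J$.

\begin{definition}
An \emph{island system} is a compact set $K$, possibly empty, with finitely many components and the following properties.
\begin{itemize}
\item Each component of $K$ has non-empty interior and is a component of $f^{-1}(K)$.
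\item $K$ contains all periodic Fatou components, and $\partial K\subset J$.
\item No critical point in $J$ lands in $K$.
\item The components of the sets $f^{-n}(K)$, $n\ge0$, are full. They are called \emph{islands}.
\end{itemize}
\end{definition}

If $J=\sph$, we take $K=\emptyset$. If $J$ is a carpet, we take the union of the closures of the periodic Fatou components. The third property then holds because, at a critical point on the boundary of a Fatou component, either two components touch or one is pinched.

Near $J$ the map $f$ expands an orbifold metric by a factor $\lambda>1$ \cite[\S19]{Mi1}. In this metric, for $x\in J$ and small $r$,
\begin{equation}\label{eq:shrink}
\text{every component of }f^{-n}(B(x,r))\text{ has diameter at most }2r\lambda^{-n}.
\end{equation}
Distinct islands are disjoint, and each island first reaches $K$ with bounded degree. Covering $\partial K$ by finitely many small balls, we see from \eqref{eq:shrink} that the islands form a null family.

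The orbit of every island contains a periodic Fatou component, so it contains an island with a critical point. The first such island is a conformal image of the given one, and we call it the \emph{type}. Let $L_1,\dots,L_k$ be the types shared by infinitely many islands. All but finitely many islands have one of these types.

\section{Uniqueness of archipelagos}\label{sec:unique}

Fix $D,D'\subset\C$, the boundary homeomorphism, and the prescribed images as in Theorem \ref{th:unique}. A homeomorphism \emph{matches} two members of the same type if it maps one onto the other and respects the markings.

\begin{lemma}\label{lem:step}
For every $\varepsilon>0$ there are a homeomorphism $\Phi\colon D\to D'$ with the prescribed values and a null family of closed Jordan discs in $D$ with disjoint interiors, called cells, such that:
\begin{itemize}
\item the cells and their images have diameter less than $5\varepsilon$, and their boundaries meet no member;
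\item $\Phi$ matches the members outside the cells bijectively with the members outside the images of the cells;
\item the prescribed members and points lie outside the cells.
\end{itemize}
\end{lemma}

\begin{proof}
Both discs have infinitely many members of each type. So we can enlarge the prescribed pairing to a finite type preserving pairing that includes every member of $D$ or $D'$ of diameter at least $\varepsilon$. The markings give homeomorphisms between small disjoint Jordan neighborhoods of paired members. By the Schoenflies theorem there is a homeomorphism $\Phi_0\colon D\to D'$ that agrees with them and has the prescribed values.

Let $S$ be $\intr D$ minus the paired members and the prescribed points, and put $S'=\Phi_0(S)$. Apply Theorem \ref{th:Moore} to the remaining members in $S$ and in $S'$. We get maps $g$ and $g'$ that collapse these members to countable sets $C$ and $C'$.

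Choose a translate of the dyadic grid whose lines avoid $C\cup\Phi_0^{-1}(C')$. Tile $S$ by a locally finite family of closed squares $Q$ of this grid, with $\diam Q<\varepsilon$ and $\diam\Phi_0(Q)<\varepsilon$. The map $g$ is injective over $\partial Q$ and has connected fibers. Hence $g^{-1}(Q)$ is a closed Jordan disc. Its diameter is less than $5\varepsilon$, and its boundary meets no member. These discs are the cells. They form a null family, because the squares accumulate only at $\partial S$, where the fibers of $g$ are points. The same statements hold for the discs $g'^{-1}(\Phi_0(Q))$.

Outside the interiors of the cells, $\Phi=g'^{-1}\circ\Phi_0\circ g$ is well defined, continuous and injective. It equals $\Phi_0$ off $S$ and preserves the orientation of the boundary of each cell. Extend it by a homeomorphism $g^{-1}(Q)\to g'^{-1}(\Phi_0(Q))$ over each cell. Both families are null, so the result is a homeomorphism.
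\end{proof}

\begin{proof}[Proof of Theorem \ref{th:unique}]
Every cell, with the members inside it, is an archipelago of the same type, and so is its image. Apply Lemma \ref{lem:step} with $\varepsilon=1/2$, then inside every cell with $\varepsilon=1/4$, and so on. We obtain homeomorphisms $\Phi_1,\Phi_2,\dots$.

For $l>m$, the map $\Phi_l$ agrees with $\Phi_m$ outside the cells of stage $m$, and it sends each such cell onto the same disc as $\Phi_m$ does. So $\Phi_m$ and $\Phi_m^{-1}$ converge uniformly, and the limit is a homeomorphism. Every member of either archipelago has positive diameter. It is therefore matched at some finite stage, and the map on it does not change afterwards.
\end{proof}

\section{Puzzle and parapuzzle}\label{sec:puzzle}

In Sections \ref{sec:puzzle} and \ref{sec:shrink}, $a_0$ is a simple Misiurewicz parameter and $K$ is an island system of $f_{a_0}$. Since $c$ is active, it lies in the Julia set of $f_{a_0}$ and is strictly preperiodic.

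\subsection{A disc that cuts no island}
Write $f=f_{a_0}$.

\begin{lemma}\label{lem:nice}
There are arbitrarily small Jordan domains $V\ni c$ and $V'\ni v$, with $f\colon V\to V'$ a double branched covering, such that:
\begin{enumerate}
\item the forward orbit of $\partial V'$ avoids $K$;
\item the union $\Gamma$ of $\partial K$ and the closure of this orbit is a hyperbolic set disjoint from $\ovl V$;
\item the moduli $\md(V'\setminus\ovl W)$ are bounded below, where $W$ runs over the components of the sets $f^{-n}(V)$ that lie in $V'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ be the set of critical points in $J$ that land on no further critical point. Then $c\in X$, and the orbit of every critical point in $J$ meets $X$. Balls are taken in the orbifold metric.

\textbf{Step 1.} There is $\varepsilon\in(0,1/2)$ with the following property. For all $x\in X$ and all small $R$, there is a Jordan domain $D_x$ whose boundary meets no island, and
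\[\ovl{B(x,2\varepsilon R)}\subset D_x\subset B(x,R).\]
Indeed, $x$ lands on a repelling periodic point outside the islands. Corollary \ref{cor:curve} gives a Jordan neighborhood of that point, inside a linearizing chart, whose boundary meets no island. Pull it back repeatedly along the cycle, and then to $x$. In a suitable chart at $x$ the resulting domains are similar to each other, and their sizes form a geometric progression. This gives the claim.

\textbf{Step 2.} Fix $n_0$ with $4\lambda^{-n_0}<\varepsilon$. Take $R$ so small that the balls $B(x,2R)$, $x\in X$, are pairwise disjoint and avoid $K$ and the orbit of $v$. We also require that their first $n_0$ forward images miss all of these balls, and that $B(c,2R)$ contains no postcritical point. Put
\[B=\bigcup_{x\in X}B(x,R),\qquad \Omega_m=\bigcup_{n=0}^m f^{-n}(B),\qquad \Omega=\bigcup_m\Omega_m .\]

We claim that every component $C$ of $f^{-1}(\Omega_m)$ that meets $B$ has diameter at most $\varepsilon R$. Assume this for $m-1$; for $m=0$ nothing is assumed. Then the component of $\Omega_m$ containing $B(x,R)$ lies in $B(x,2R)$. Let $n\ge1$ be minimal such that $f^n(C)$ meets $B$. Then $f^n(C)\subset\Omega_m$, so $f^n(C)\subset B(x,2R)$ for some $x$. Since $C$ meets $B$, we have $n>n_0$. The claim now follows from \eqref{eq:shrink}.

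Let $E_x$ be the union of $B(x,\varepsilon R)$ and the components of $f^{-1}(\Omega)$ that meet it. By the claim, $\ovl{E_x}\subset D_x$. Moreover $\partial E_x$ is disjoint from $f^{-1}(\Omega)$, so
\begin{equation}\label{eq:E}
f^n(\partial E_x)\cap B=\emptyset\qquad\text{for all }n\ge1.
\end{equation}

\textbf{Step 3.} Add to $\ovl{E_x}$ all islands that meet it, and fill in the holes. We obtain a full continuum $F_x\subset D_x$ that contains every island it meets. Put $F=\bigcup_xF_x$.

We have $f^n(\partial F)\cap F=\emptyset$ for $n\ge1$. To see this, note that a point $z\in\partial F_x$ lies on $\partial E_x$ or in an island $L$ that meets $\partial E_x$. In the first case \eqref{eq:E} applies. In the second case $f^n(z)\in F$ would give $f^n(L)\subset F\subset B$, contrary to \eqref{eq:E}.

Hence any two components of the sets $f^{-n}(F)$, $n\geq0$, are nested or disjoint. They are full, and they form a null family by \eqref{eq:shrink}. The maximal ones, together with the islands outside them, form a null family of disjoint full continua that misses $v$.

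Choose a small $V'\ni v$ by Corollary \ref{cor:curve}, and let $V\Subset\intr F_c$ be its preimage at $c$. Then (1) holds. The set $\Gamma$ is forward invariant, lies in $J$, and avoids $\intr F\supset X$. So it contains no critical point, and (2) follows from Ma\~n\'e's theorem. Finally, choose a Jordan domain $\widehat V$ with $\ovl V\subset\widehat V\subset F_c$. Its pullbacks are univalent and avoid $\partial V'$, which gives (3).
\end{proof}

For each $L_i$, fix an island $L_i^*$ of type $L_i$ that is not in the forward orbit of any critical island. Take $V$ so small that $\ovl V$ avoids the orbits of the $L_i^*$, the orbits of the critical islands, and the closures of the passive critical orbits. We also require that all islands in $V'$ have types among $L_1,\dots,L_k$.

Over a small parameter disc $\NN\ni a_0$ the set $\Gamma$ moves holomorphically. Extending the motion to the sphere defines $K(a)$ and $V'(a)$. Let $V(a)$ be the preimage of $V'(a)$ at $c(a)$. After shrinking $\NN$, the following holds for all $a\in\NN$.
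\begin{itemize}
\item The map $f_a\colon V(a)\to V'(a)$ is a double covering branched at $c(a)$.
\item The components of $K(a)$ are components of $f_a^{-1}(K(a))$, and $K(a)$ avoids $\ovl{V(a)}$.
\item The sets $f_a^n(\partial V(a))$, $n\ge1$, avoid $\ovl{V(a)}\cup K(a)$.
\item The passive critical orbits avoid $\ovl{V(a)}\cup\partial K(a)$.
\end{itemize}
The last property holds because passive orbits depend equicontinuously on $a$.

\subsection{Pieces and tiles}
Let $N_a(z)\in\{0,1,\dots,\infty\}$ be the number of times $n\ge0$ at which $f_a^n(z)\in V(a)$. A \emph{piece of depth $j\ge1$} is a component of $\{N_a\ge j\}$.

The orbit of $\partial V(a)$ never returns to $\ovl{V(a)}$. Consequently a piece of depth $j$ is a component of $f_a^{-n}(V(a))$, where $n$ is the common time of the $j$-th visit. On its boundary $N_a=j-1$, and distinct pieces of the same depth have disjoint closures. Pieces of depth $1$ are mapped conformally onto $V(a)$.

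The islands of $f_a$ are the components of the sets $f_a^{-n}(K(a))$. The function $N_a$ is constant on each island; its value is the \emph{depth} of the island.

A \emph{tile of order $j\ge0$} is either the closure of a piece of depth $j+1$ or an island of depth $j$. Tiles of the same order are disjoint. For $j\ge1$, each tile of order $j$ lies in a piece of depth $j$. The boundaries of the tiles of order at most $j$ make up the set
\[Z_j(a)=\{z:\ N_a(z)\le j\ \text{ and }\ f_a^n(z)\in\partial V(a)\cup\partial K(a)\text{ for some }n\ge0\}.\]

\begin{lemma}\label{lem:motion}
Let $\YY\subset\NN$ be a topological disc on which $N_a(v(a))\ge j$. Then $Z_j(a)$ moves holomorphically over $\YY$, by continuation of preimages of points of $\Gamma(a)$. Every extension $h_a$ of this motion to the sphere preserves the pieces of depth at most $j+1$ and the islands of depth at most $j$.
\end{lemma}

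\begin{proof}
We have $N_a(c(a))\ge j+1$, so $Z_j(a)$ contains no critical point. Continue a point of $Z_j$ along a path in $\YY$ by the implicit function theorem. No earlier point of its orbit can hit $\partial V(a)$, because the orbit of $\partial V(a)$ never returns to $\partial V(a)\cup\partial K(a)$. So $N_a$ stays constant, no critical point is met, and the continuation exists along the whole path.

The continuation is single valued because $\YY$ is simply connected. Two continued points cannot collide, since the motion of $\Gamma$ is injective and their orbits are unramified. This proves the first assertion.

Now let $z\notin Z_j$, so that $h_a(z)\notin Z_j(a)$ for all $a\in\YY$. The times of the first $j+1$ visits of $h_a(z)$ to $V(a)$ can change only if its orbit hits $\partial V(a)$ after at most $j$ visits. This would put $h_a(z)$ in $Z_j(a)$. For the same reason, an orbit with at most $j$ visits cannot cross $\partial K(a)$.
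\end{proof}

Let $h^0_a$ be such an extension for $j=0$ and $\YY=\NN$, based at $a_0$. It shows that, for every $a\in\NN$, the tiles of order $0$ form a null family of full continua, and that Lemma \ref{lem:nice}(3) holds for $f_a$.

Tiles of order $i\ge1$ arise from tiles of order $i-1$ in $V'(a)$. One lifts them to $V(a)$, and then conformally to the pieces of depth $1$. Under the assumption of Lemma \ref{lem:motion}, this has three consequences.
\begin{itemize}
\item Pieces of depth at most $j+1$ are Jordan domains.
\item Islands of depth between $1$ and $j$ are conformal copies of islands of depth $0$ in $V'(a)$. Through $h^0_a$ they inherit a type $L_i$ and a marking.
\item For $1\le i\le j$, the tiles of order $i$ inside a given piece of depth $i$ form a null family. Indeed, they are the preimages of tiles of order $0$ under a single proper map onto $V'(a)$.
\end{itemize}

\subsection{Parapuzzle pieces}
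For $n\ge0$ define
\[\psi_n\colon\NN\to\sph,\qquad\psi_n(a)=(h^0_a)^{-1}\bigl(f_a^n(v(a))\bigr).\]
If $\psi_n$ were constant, the orbit of $f_a^n(v(a))$ would avoid $V(a)$ for all $a$, and $c$ would be passive by Montel's theorem. So $\psi_n$ is open and discrete by Lemma \ref{lem:qr}.

The point $\psi_0(a_0)=v(a_0)$ lies in no tile. By Corollary \ref{cor:curve} it has a small Jordan neighborhood $V''\subset V'$ whose boundary avoids the tiles of order $0$. Let $\YY_0$ be the component of $\psi_0^{-1}(V'')$ containing $a_0$, and put
\[\DD=\ovl{\YY_0}.\]
For small $V''$ this is a closed Jordan disc, and $\psi_0\colon\DD\to\ovl{V''}$ is a covering branched at most at $a_0$. So the preimage of a tile of order $0$ in $V''$ is a finite union of homeomorphic copies of it.

A \emph{parapuzzle piece of depth $j$} is a component $\YY_j$ of $\{a\in\YY_0: N_a(v(a))\ge j\}$. For $a\in\YY_j$, $j\geq1$, let $Y_j(a)$ be the piece of depth $j$ that contains $v(a)$.

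\begin{lemma}\label{lem:para}
Every parapuzzle piece $\YY_j$, $j\ge1$, is a Jordan domain compactly contained in a piece $\YY_{j-1}$. As $a$ goes once around $\partial\YY_j$, the point $v(a)$ goes once around the moving curve $\partial Y_j(a)$.

Let $h_a^j$ be a motion over $\YY_j$ as in Lemma \ref{lem:motion}, with any base point, and put $\varphi_j(a)=(h^j_a)^{-1}(v(a))$. For every tile $E\subset Y_j$ of order $j$, the map $\varphi_j$ is an orientation preserving homeomorphism from a neighborhood of $\varphi_j^{-1}(E)$ onto a neighborhood of $E$.
\end{lemma}

\begin{proof}
We use induction, starting from $\varphi_0=\psi_0$. The first assertion follows from the second one at depth $j-1$, since $\varphi_{j-1}$ maps $\ovl{\YY_j}$ homeomorphically onto $\ovl{Y_j}$.

Let $f_a^n$ be the iterate that maps $Y_j(a)$ onto $V'(a)$. It maps $E(a)=h_a^j(E)$ onto a tile of order $0$ inside $V'(a)$. That tile moves over all of $\NN$, so for $a\in\DD$ it stays a definite distance from $\partial V'(a)$. Hence $E(a)$ stays a definite distance from $\partial Y_j(a)$ for all $a\in\YY_j$.

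Near $\partial\YY_j$, the point $v(a)$ is close to $\partial Y_j(a)$ and winds once around it. By the argument principle, for each $z\in E$ the equation $v(a)=h^j_a(z)$ has exactly one solution in $\YY_j$, and it is simple. These solutions form a compact set. On this set the quasiregular map $\varphi_j$ is injective and has local degree one. So it is injective on a neighborhood.
\end{proof}

A \emph{parameter island} is a component of $\varphi_j^{-1}(E)$ in $\YY_j$, where $j\ge0$ and $E$ is an island of depth $j$. It receives its type and marking from $E$. The parameter islands are pairwise disjoint. Their union is the set of $a\in\DD$ for which $c(a)$ lands in $K(a)$.

\section{Small copies and shrinking}\label{sec:shrink}

\subsection{Annuli}
Fix $a_1\in\DD$ with $N_{a_1}(v(a_1))=\infty$, and write $f=f_{a_1}$. Let $\YY_1\Supset\YY_2\Supset\cdots$ be the parapuzzle pieces around $a_1$, and base the motions $h^j$, $j\geq1$, at $a_1$. Let $Y_j(z)$ be the piece of depth $j$ of $f$ containing $z$. Put
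\[A_j(z)=Y_j(z)\setminus\ovl{Y_{j+1}(z)},\qquad \cA_j=\YY_j\setminus\ovl{\YY_{j+1}}.\]

\begin{lemma}\label{lem:transfer}
Let $1\le i\le l<j$. Suppose that $f^n\colon A_j(v)\to A_i(f^n(v))$ is an unbranched covering of degree $d$. Then
\[\psi(a)=(h^l_a)^{-1}\bigl(f_a^n(v(a))\bigr)\]
is a covering $\cA_j\to A_i(f^n(v))$ of degree $d$ that respects the inner and outer boundaries. It is $\kappa_l$-quasiregular, where $\kappa_l$ does not depend on $j$ or $n$. In particular, $\md\cA_j\ge\kappa_l^{-1}\md A_j(v)$.
\end{lemma}

\begin{proof}
Both $Y_j(v)$ and $Y_{j+1}(v)$ move over $\YY_j$, and $f_a^n$ keeps degree $d$ on each of them. So $f_a^n$ maps the moved annulus onto $h^l_a(A_i(f^n(v)))$.

By Lemma \ref{lem:para}, $v(a)$ lies in the moved annulus for $a\in\cA_j$, and on its corresponding boundary curve for $a\in\partial\cA_j$. Thus $\psi$ is a proper map between annuli. Lemma \ref{lem:qr}, applied on $\YY_{l+1}\Subset\YY_l$, shows that it is $\kappa_l$-quasiregular. By the Riemann--Hurwitz formula it is a covering. On $\partial\YY_{j+1}$ we have $\psi=f^n\circ\varphi_j$, so the degree is $d$.
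\end{proof}

\subsection{Yoccoz's dichotomy}
Let $R$ be the first return map of $f$ to $V(a_1)$. We call $a_1$ \emph{renormalizable} if there is $p\ge1$ such that $R^p(c)\in Y_j(c)$ for all $j$.

The map $R$ sends pieces onto pieces and lowers the depth by one. It has degree two on the pieces containing $c$ and degree one on the others. So the critical tableau obeys the usual rules, and the following holds.

\begin{theorem}[{\cite[\S4]{BH}, \cite[\S1]{Mi2}}]\label{th:tableau}
Suppose that $a_1$ is not renormalizable and that the orbit of $v$ visits every $Y_j(c)$. Then there is a set $I$ of depths such that $\sum_{j\in I}\md A_j(c)=\infty$, and each $A_j(c)$, $j\in I$, is mapped by an iterate onto $A_1(c)$ as an unbranched covering.
\end{theorem}

\begin{proposition}\label{prop:dich}
If $a_1$ is not renormalizable, then $\bigcap_j\YY_j=\{a_1\}$ and $c$ lies in the Julia set of $f$. If $a_1$ is renormalizable, then $\bigcap_j\YY_j$ is the connectedness locus of a family as in Theorem \ref{th:DH}.
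\end{proposition}

\begin{proof}
\textbf{Non-renormalizable case.} If the orbit of $v$ visits every $Y_j(c)$, use the annuli $A_{j-1}(v)=f(A_j(c))$, $j\in I$, from Theorem \ref{th:tableau}. Lemma \ref{lem:transfer} applies to all but finitely many of them, with $i=l=1$.

Otherwise the orbit of $v$ avoids some $Y_i(c)$. For every visit $w=f^n(v)\in V(a_1)$, the annulus $A_i(w)$ then pulls back conformally to an annulus $A_j(v)$, and different visits give different $j$. An iterate maps $Y_i(w)$ onto $V'(a_1)$ with degree at most $2^i$, and it maps $Y_{i+1}(w)$ onto a piece of depth $1$. By Lemma \ref{lem:nice}(3), the moduli of the $A_i(w)$ are bounded below. Lemma \ref{lem:transfer} applies with $l=i$.

In both situations $\sum_j\md A_j(v)=\sum_j\md\cA_j=\infty$. So both nests shrink to points. The curves $\partial Y_j(v)$ lie in the Julia set, hence so do $v$ and $c$.

\textbf{Renormalizable case.} Take $p$ minimal, and let $t$ be the time of the $p$-th return of $c$. There is $j_1$ such that, for all $j\ge j_1$,
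\begin{equation}\label{eq:ren}
f^t\colon Y_{j+p}(v)\to Y_j(v)
\end{equation}
has degree two and critical value $v$.

Put $j_2=j_1+p$. The map \eqref{eq:ren} with $j=j_1$ persists over $\YY_{j_2-1}$. For $a\in\YY_{j_2}$, restrict it to the preimage of $Y_{j_2}(a)$. By Lemma \ref{lem:para}, these quadratic-like maps satisfy the assumptions of Theorem \ref{th:DH}. Let $\MM'$ be the connectedness locus.

For $a\in\bigcap_j\YY_j$ all the maps \eqref{eq:ren} persist, so $v(a)$ does not escape and $a\in\MM'$. Conversely, $\MM'$ is connected, contains $a_1$, and satisfies $N_a(v(a))=\infty$ throughout. Hence it lies in every $\YY_j$.
\end{proof}

We call the sets $\MM'$ obtained in this way \emph{small copies}. The \emph{members} of $\DD$ are the small copies and the parameter islands. They are pairwise disjoint and lie in $\intr\DD$. The function $N_a(v(a))$ is constant on each of them. So a member that meets a parapuzzle piece is contained in it.

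\subsection{The members form a null family}
\begin{proposition}\label{prop:null}
For every $\varepsilon>0$, only finitely many members have diameter at least $\varepsilon$.
\end{proposition}

\begin{proof}
Otherwise there are distinct members $\OO_m$ that converge, in the Hausdorff metric, to a non-degenerate continuum $\XX\subset\DD$. Choose $a_1\in\XX$.

\textbf{Case 1: $N_{a_1}(v(a_1))<\infty$.} An orbit meets $\partial V(a_1)$ at most once. So for large $n$, the point $z=\psi_n(a_1)$ lies in the closure of no piece of depth $1$. Fix such an $n$. Each continuum $\psi_n(\OO_m)$ is covered by the tiles of order $0$, so it lies in one tile $E_m$.

Suppose that infinitely many $E_m$ are distinct. Their diameters tend to zero, so $\psi_n$ is constant on $\XX$. This is impossible, because $\psi_n$ is discrete.

Otherwise we may assume that $E_m=E$ for all $m$. Then $z\in E$, so $E$ is an island and the $\OO_m$ are parameter islands. Iterates map the boundary of an island onto the boundary of its image. Hence $\psi_n(\partial\OO_m)=\partial E$ for every $m$. So $\psi_n$ has an infinite fiber in $\DD$, which again contradicts discreteness.

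\textbf{Case 2: $N_{a_1}(v(a_1))=\infty$.} Every piece $\YY_j\ni a_1$ contains $\OO_m$ for all large $m$. Thus $\XX\subset\bigcap_j\YY_j$. By Proposition \ref{prop:dich}, $a_1$ is renormalizable and this intersection is a small copy. Discard that copy from the sequence. Members do not meet the boundaries of parapuzzle pieces, so $\OO_m\subset\cA_j$ for some $j=j(m)\to\infty$.

Write $j=i+sp$ with $j_1<i\le j_1+p$. By \eqref{eq:ren}, the iterate $f^{st}$ maps $A_{j+e}(v)$ onto $A_{i+e}(v)$ as an unbranched covering for $e=-1,0,1$. Apply Lemma \ref{lem:transfer} to these three annuli with $l=j_1+p+1$. For large $m$ we get a $\kappa_l$-quasiregular covering
\[\psi\colon\ \YY_{j-1}\setminus\ovl{\YY_{j+2}}\ \longrightarrow\ \widehat A_i=Y_{i-1}(v)\setminus\ovl{Y_{i+2}(v)}.\]

The continuum $\psi(\OO_m)$ is covered by tiles of order $i$ in $A_i(v)$, so it lies in one such tile $E$. These tiles form a null family of full continua in a compact part of $\widehat A_i$, and $i$ takes only $p$ values. Hence there is $\mu>0$, independent of $m$, and a Jordan domain $\widehat E$ with
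\[E\subset\widehat E\subset\widehat A_i,\qquad\md(\widehat E\setminus E)\ge\mu .\]

Lifting $\widehat E$ by $\psi$ gives a topological disc that contains $\OO_m$ with a collar of modulus at least $\mu/\kappa_l$. This disc does not contain $a_1$. Therefore
\[\diam\OO_m\le C\dist(\OO_m,a_1)\longrightarrow0,\]
where $C$ does not depend on $m$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

We first prove the general statement.

\begin{theorem}\label{th:general}
Let $a_0$ be a simple Misiurewicz parameter. Suppose that $f_{a_0}$ has an island system, with types $L_1,\dots,L_k$ as in Subsection \ref{sub:islands}. Then $a_0$ has arbitrarily small neighborhoods $\DD$ that are archipelagos of type $(\MM,L_1,\dots,L_k)$. The point $a_0$ lies in no member.
\end{theorem}

\begin{proof}
The members of $\DD$ are marked by Lemma \ref{lem:para} and Theorem \ref{th:DH}. They are disjoint, and they form a null family by Proposition \ref{prop:null}. Two properties remain.

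\textbf{The stable set.} On the interior of a member, the orbit of $c(a)$ is eventually confined to $K(a)$ or to a cycle of small filled Julia sets. So $c$ is passive there.

Let $a\in\DD$ lie in no member. We claim that $c(a)$ lies in the Julia set, and that $a$ is a limit of parameters at which $c$ is periodic. These two facts imply that $a$ is unstable.

Suppose first that $N_a(v(a))=\infty$. Then Proposition \ref{prop:dich} gives the first fact, and the pieces $\YY_j$ shrink to $a$. Along $\partial\YY_j$ some iterate of $v$ winds around $\partial V$. By the argument principle it equals $c$ at some point of $\YY_j$.

Suppose next that $N_a(v(a))<\infty$. For large $n$, the point $z=\psi_n(a)$ lies in no tile of order $0$. So $z$ is in the Julia set of $f_{a_0}$, and every neighborhood of $z$ contains the closure of a piece of depth $1$. The boundaries of these pieces remain in the Julia set under $h^0_a$, which gives the first fact. The map $\psi_n$ sends small neighborhoods of $a$ properly onto neighborhoods of $z$. Applying the argument principle on the preimages of these pieces gives the second fact.

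By Sierpi\'nski's theorem, a closed disc that is not contained in one member contains a point outside all members. So boundary points of members are limits of unstable parameters, and are unstable themselves.

\textbf{Density.} Let $\mathcal G\subset\intr\DD$ be a connected open set that does not lie in a single member. It contains a point $a$ outside all members. Since the family is null, every member that comes close enough to $a$ lies in $\mathcal G$.

Parameters with $c$ periodic accumulate at $a$, and they belong to small copies. Also, $c$ is active at $a$. By Montel's theorem there are parameters $b$ arbitrarily close to $a$ for which $c(b)$ lands in the interior of $h^0_b(L_i^*)$. By the choice of $L_i^*$, these belong to parameter islands of type $L_i$. So $\mathcal G$ contains members of all types. Here, as in Section \ref{sec:unique}, the density condition in the definition of an archipelago is understood for connected open sets.
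\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Use the island systems of Subsection \ref{sub:islands}. For the sphere there are no islands. For a carpet every parameter island is a closed Jordan disc. We give all of them the type $\disk$ and mark them by Riemann maps. All markings are then conformal on the interiors. Theorem \ref{th:unique}, with $a_0\mapsto a_0'$ prescribed, gives the required homeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sphere}]
By Baire's theorem the preperiodic relations hold identically, so those critical points are passive. Near a bifurcation parameter, choose three repelling periodic points outside their orbits. By Montel's theorem, the remaining critical point lands non-persistently on one of the three at arbitrarily close parameters. These are simple Misiurewicz parameters. The corresponding maps are postcritically finite and have no periodic critical point, so their Julia set is the sphere. Apply Theorem \ref{th:main}(1).
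\end{proof}

\section{The slices $\VV_n$}\label{sec:Vn}

\subsection{Islands in $\VV_n$}
For $n\ge3$, let $\PP_n\subset\VV_n$ be the set of maps $f$ that have a compact set $K$ with the following properties.
\begin{itemize}
\item $K$ is a finite disjoint union of full continua that are cyclically permuted by $f$, and each of them is a component of $f^{-1}(K)$.
\item $K$ contains the immediate basin of the marked cycle, but not the free critical point.
\item $\partial K$ is hyperbolic.
\end{itemize}
Let $K_0$ be the component of $K$ that contains the marked critical point. Hyperbolic sets are stable, so $\PP_n$ is open and $K$ moves locally by an isotopy of the sphere.

\begin{theorem}\label{th:Vngen}
An open dense subset of $\partial\MM_n\cap\PP_n$ is covered by the interiors of archipelagos of type $(\MM,K_0)$.

Let $p$ be a center of period $n$ that lies in a primitive copy of $\MM$ other than $\MM$ itself. Then $\partial\MM_n\cap\PP_n$ meets the closure of the hyperbolic component of $p$ in $\VV_n$, at a map whose set $K_0$ is homeomorphic to the small filled Julia set of $p$.
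\end{theorem}

\begin{proof}
Near a point of $\partial\MM_n\cap\PP_n$, choose three repelling periodic points outside $K$. By Montel's theorem, the free critical point lands non-persistently on one of them at arbitrarily close parameters. These are simple Misiurewicz parameters. At such a parameter the only island that contains a critical value is $f(K_0)$, and its full preimage is $K_0$. So every island is a conformal copy of $K_0$, and $K$ is an island system. The first assertion follows from Theorem \ref{th:general}.

By \cite{HT}, the mating $g$ of $p$ with $z^2+1/4$ exists, as the limit of a pinching path in the hyperbolic component of $p$. The Julia set of $z^2+1/4$ is a Jordan curve. So the filled Julia set of $p$ embeds equivariantly in the sphere of $g$, as a completely invariant set.

Let $K$ be the image of the cycle of small filled Julia sets. These sets are pairwise disjoint, so $K$ contains no fixed point. In particular it misses the parabolic fixed point of $g$, which attracts the free critical point. By Ma\~n\'e's theorem $\partial K$ is hyperbolic, so $g\in\PP_n$.

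The parabolic point does not persist in $\VV_n$. Otherwise a component of $\VV_n$ would coincide with the line of maps that have a fixed point of multiplier $1$. That line contains $z+1/z$, which has no periodic critical point. Hence $g\in\partial\MM_n$.
\end{proof}

\subsection{Proof of Theorem \ref{th:Vn}}
For $a\in\VV(p)$, let $K(a)$ be the closure of the immediate basin of the marked cycle. We show that $\VV(p)\subset\PP_n$ with this choice of $K$.

The free critical point is not in the immediate basin. So the B\"ottcher parametrizations of its $n$ components are univalent on the whole unit disc, and they depend holomorphically on $a$. By the $\lambda$-lemma, $K(a)$ moves holomorphically and equivariantly. Thus $K(a)$ consists of $n$ disjoint closed Jordan discs, as it does for $p$.

Extend the motion locally to a motion $h_a$ of the sphere. The map $a\mapsto h_a^{-1}(c(a))$ omits $\intr K$. If it takes a value in $\partial K$, then it is not open, so it is constant by Lemma \ref{lem:qr}. Hence the set of $a\in\VV(p)$ with $c(a)\in\partial K(a)$ is open and closed. It does not contain $p$, so it is empty. Therefore $f_a$ is locally injective near $\partial K(a)$, and each of the $n$ discs is a component of $f_a^{-1}(K(a))$.

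Quasiconformal maps are H\"older. So an arc of $\partial K(a)$ of angular length $2^{-k}$ has diameter at most $C\theta^k$ with $\theta<1$, because this holds for $p$. Let $x,y$ be at angular distance $2^{-k-1}$ on one boundary circle. The distances between their first $nk$ iterates have bounded sum. Therefore
\[\|Df_a^{nk}(x)\|\asymp\frac{\dist(f_a^{nk}(x),f_a^{nk}(y))}{\dist(x,y)}\ge C'\theta^{-k}.\]
Thus $\partial K(a)$ is hyperbolic, and $\VV(p)\subset\PP_n$.

The map $g$ from the proof of Theorem \ref{th:Vngen} lies in the open set $\PP_n$, hence outside $\BB_n$. It also lies in the closure of the hyperbolic component of $p$. So $g\in\partial\MM_n\cap\VV(p)$.

Now apply Theorem \ref{th:Vngen}, with $K_0$ a closed disc. The free critical point is attracted by the marked cycle exactly on the interiors of the parameter islands. So these interiors are the capture components. \qed

\subsection{Proof of Corollary \ref{cor:Vn}}
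The set $\MM_n\cap\DD$ is obtained from $\DD$ by deleting a null family of Jordan domains with disjoint closures. Hence it is locally connected. Collapse the small copies by Theorem \ref{th:Moore}. The deleted domains become dense, and Whyburn's theorem \cite{Wh} identifies the remainder as a carpet. This proves (1).

The interiors of the members are dense in $\DD$. Capture components are hyperbolic. A map in a small copy is hyperbolic if and only if its straightening is. This proves (2).

For (3), apply Theorem \ref{th:unique} with $D=D'=\DD$, the identity on the boundary, and the two members exchanged. Extend by the identity outside $\DD$. Since $\partial\DD\subset\partial\MM_n$, the resulting homeomorphism is conformal on the whole stable set. It is the identity just outside $\DD$ but not inside, so it is not conformal. \qed

\end{document}
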